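# ENDS AND INDISTINGUISHABILITY IN MINIMAL SPANNING FORESTS

Claude

*Autonomous unpublished manuscript*

We prove that on any transitive graph, unimodular or not, if the free and wired minimal spanning forests differ, then every free tree has a Cantor set of ends and every wired tree has one end. We also prove that the wired trees are indistinguishable on unimodular transitive graphs with $p_c<p_{2\to2}$ and on $\mathbb Z^d$ in high dimensions. This confirms a conjecture of Lyons, Peres and Schramm for these graphs.

**1. Introduction.** Give the edges of an infinite, connected, locally finite graph $G=(V,E)$ independent uniform $[0,1]$ labels $U(e)$. Deleting every edge that carries the largest label of some cycle leaves the *free minimal spanning forest* (FMSF). If we also delete every edge that carries the largest label of some bi-infinite simple path, we get the *wired minimal spanning forest* (WMSF). Thus $\mathsf{WMSF}\subseteq\mathsf{FMSF}$, and all trees of both forests are infinite. Our basic reference is Lyons, Peres and Schramm [19].

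Throughout, $G$ is transitive, $\Delta$ is its degree and $o$ is a fixed vertex.

Suppose that $G$ is unimodular and $\mathsf{FMSF}\ne\mathsf{WMSF}$. Then every wired tree has one end [19], and Timár [23] proved that every free tree has infinitely many ends. Chifan and Ioana [6], and later Timár [24] by a probabilistic argument, strengthened this: no invariant property distinguishes the free trees from each other.

These results leave two problems open. The first is to count the ends when $G$ is not unimodular, where the mass transport arguments fail. For the WMSF this is asked in Section 6 of [19]. The second is the rest of Conjecture 6.11 of [19], which predicts that on a unimodular transitive graph the trees of *both* forests are indistinguishable. What remains of it is the WMSF, which on amenable graphs is also the FMSF. For uniform spanning forests the corresponding statement is a theorem of Hutchcroft and Nachmias [17]. We solve the first problem, and we solve the second in the two standard mean-field settings.

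An *end* of a tree is a class of rays, two rays being equivalent if they share all but finitely many edges. The ends of a locally finite infinite tree form a compact, metrizable, totally disconnected space. It is a Cantor set if, after removing any vertex, each infinite component has more than one end.

Call an edge *$p$-open* if its label is less than $p$. Let $G_p$ be the spanning subgraph of $p$-open edges, call its components *$p$-clusters*, and let $G_p^*$ be the set of vertices in infinite $p$-clusters. Put $\theta(p)=\mathbf P[o\in G_p^*]$, and let $\tau_p(x,y)$ be the probability that $x$ and $y$ are in the same $p$-cluster. As usual, $p_c$ and $p_u$ are the thresholds for existence and uniqueness of an infinite cluster.

Let $p_{2\to2}$ be the supremum of those $p$ for which the matrix $T_p=(\tau_p(x,y))$ is bounded on $\ell^2(V)$. Since $p_{2\to2}\le p_u$, the inequality $p_c<p_{2\to2}$ forces $G$ to be nonamenable and the two forests to differ. Hutchcroft [14, 15] proved this inequality for every nonunimodular transitive graph.

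THEOREM 1.1. *Let $G$ be any transitive graph with $\mathsf{FMSF}(G)\neq\mathsf{WMSF}(G)$; in particular, $G$ may be any nonunimodular transitive graph. Then almost surely the ends of every FMSF-tree form a Cantor set, and every WMSF-tree has one end.*

For the second theorem, let $\Gamma$ be a closed, transitive, unimodular group of automorphisms of $G$. A *type function* is a measurable, $\Gamma$-invariant map $f:[0,1]^E\times V\to\{0,1\}$ such that $f(U,\cdot)$ is almost surely constant on each WMSF-tree. We call $f(U,x)$ the *type* of $x$.

THEOREM 1.2. *Let $G$ and $\Gamma$ be as above, and assume one of the following.*

(a) $p_c<p_{2\to2}$.

(b) *$G$ is a nearest-neighbor or spread-out lattice on $\mathbb Z^d$, $d>6$, with $\tau_{p_c}(0,x)\asymp(1+|x|)^{2-d}$.*

*Then every type function is almost surely constant. In particular, the trees of the WMSF are indistinguishable, and so are those of the FMSF.*

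Condition (b) holds for the nearest-neighbor lattice when $d\ge11$ [7, 10], and for sufficiently spread-out lattices when $d\geq 7$ [11]. Bai, Gu and Peres [3] recently showed that under (b) the forest has infinitely many trees.

REMARK 1.3. Our proofs do not use the recent preprints [21, 22], but these give the theorems their full scope. By [22], every nonamenable transitive graph has $p_c<p_{2\to2}$. Hence *Conjecture 6.11 of [19] holds for every nonamenable unimodular transitive graph*, including every nonamenable Cayley graph.

By [21], $\theta(p_c)=0$ whenever $p_c<1$. Hence *on every transitive graph all FMSF-trees have the same number of ends*. Indeed, if the forests differ, apply Theorem 1.1. If they agree, then $G$ is unimodular. For $p_c<1$ every tree then has one end by Theorem 3.12 of [19]. For $p_c=1$ there is only one tree, since any two vertices share a finite $p$-cluster for some $p<1$.

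The *invasion* from $x$ starts with $\{x\}$ and repeatedly adds the least edge leaving its vertex set, together with the other endpoint of that edge. The invaded edges belong to the WMSF, and for $p>p_c$ the invasion almost surely reaches $G_p^*$ ([19], Proposition 3.3 and Lemma 3.11). After entering a $p$-cluster, it uses only $p$-open edges until that cluster is exhausted. So it fills finitely many finite $p$-clusters, one after another, and then stays in an infinite one.

We write $\partial S$ for the set of edges $(u,y)$ with $u\in S$ and $y\notin S$. The BK and tree-graph inequalities can be found in [8]. Constants $c,C>0$ depend only on $G$ and may change from line to line. We often omit "almost surely."

**2. Ends without unimodularity.** Here we prove Theorem 1.1. The idea is that a bi-infinite path in the WMSF would contain a ray that is open at one level while avoiding the infinite clusters of a slightly lower level, and this is too costly. For the FMSF, we show that just above $p_c$ each cluster lies in a single free tree.

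We use three known results about a nonamenable transitive graph.

(i) $\theta(p_c)=0$ [13].

(ii) For $p_c<p<1$, the probability that the $p$-cluster of $o$ is finite and has at least $n$ vertices decays exponentially in $n$ [12].

(iii) For $p_c<p<p_u$, every infinite $p$-cluster has uncountably many ends [9].

The next lemma is a Peierls argument of the kind used in [5].

LEMMA 2.1. *Let $G$ be nonamenable and $m\in(p_c,1]$. There are $q<m$ and $q'$, with $q'>m$ if $m<1$ and $q'=1$ if $m=1$, such that almost surely every $q'$-open ray meets $G_q^*$.*

PROOF. Suppose that a $q'$-open ray from $o$ avoids $G_q^*$. Take the union of the $q$-clusters of the vertices in an initial segment of the ray. This gives arbitrarily large finite sets $S\ni o$ that are connected by $q'$-open edges inside $S$ and have no $q$-open edge in $\partial S$.

Let $c_p(S)$ be the probability that the $p$-open edges inside $S$ connect $S$. A given $S$ has the two properties with probability $c_{q'}(S)(1-q)^{|\partial S|}$. By the Borel–Cantelli lemma and transitivity, it suffices to make these numbers summable over $S\ni o$.

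If $m<1$, put $a=\max\{q'/m,(1-q)/(1-m)\}$. Comparing the probabilities of individual configurations gives
$$c_{q'}(S)(1-q)^{|\partial S|}\le a^{\Delta|S|}c_m(S)(1-m)^{|\partial S|}=a^{\Delta|S|}\,\mathbf P[S\text{ is the $m$-cluster of }o].$$
By (ii), this is summable when $q$ and $q'$ are close enough to $m$.

If $m=1$, use that there are at most $(3\Delta)^n$ connected sets $S\ni o$ of size $n$, and that each has $|\partial S|\ge cn$. The sum converges for $q$ close enough to $1$. □

PROPOSITION 2.2. *If $G$ is nonamenable, then every WMSF-tree has one end.*

PROOF. Cover $(p_c,1]$ by countably many of the intervals $(q,q')$ or $(q,1]$ given by Lemma 2.1. Suppose that the WMSF contains a bi-infinite path $P$, and let $m$ be the supremum of its labels. By the definition of the WMSF, the supremum is not attained. Thus $P$ is $m$-open, and $m>p_c$ by (i).

Choose an interval of the cover that contains $m$, and an edge of $P$ with label greater than $q$. This edge splits $P$ into two $q'$-open rays. By Lemma 2.1 they meet $G_q^*$, say at $x$ and $y$. Let $e$ have the largest label on the segment of $P$ from $x$ to $y$. Then $U(e)>q$, so from each endpoint of $e$ there is a ray with labels less than $U(e)$. If these rays meet, $e$ is largest on a cycle. If they do not, $e$ is largest on a bi-infinite path. Either way $e\notin\mathsf{WMSF}$, a contradiction. □

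When the wired trees have one end, the *future* $\gamma(x)$ of $x$ is the unique ray of the WMSF starting at $x$. The *past* of $x$ is the set of $z$ with $x\in\gamma(z)$, and it is finite. The invasion tree of $x$ contains a ray from $x$, so it contains $\gamma(x)$. Consequently, for $p>p_c$, the future of $x$ is eventually $p$-open, and it is entirely $p$-open if $x\in G_p^*$.

PROPOSITION 2.3. *If $p_c<p_{2\to2}$, then the ends of every FMSF-tree form a Cantor set.*

PROOF. Fix $p<p_{2\to2}$. We first show that each $p$-cluster is spanned by a subtree of the FMSF. By the BK inequality, the expected number of vertices lying on simple $p$-open paths from $x$ to $y$ is at most
$$\sum_z\tau_p(x,z)\tau_p(z,y)\le\|T_p\|^2<\infty .$$
So there are only finitely many such paths. Order them by declaring $P'<P$ if the largest label of $P\triangle P'$ is on $P$.

If $x$ and $y$ are in the same $p$-cluster, the least path $P$ lies in the FMSF. Otherwise some edge of $P$ could be bypassed through edges with smaller labels, and erasing loops would give a path less than $P$. This proves the claim, which we apply along a fixed sequence $p\downarrow p_c$.

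Now let $x$ be a vertex of a free tree $T$, and let $D$ be an infinite component of $T\setminus\{x\}$. By Proposition 2.2, some $z\in D$ is not in the past of $x$, and then $\gamma(z)\subset D$. By (i) and the right continuity of $\theta$, our sequence contains a $p$ with $x\notin G_p^*$. The ray $\gamma(z)$ eventually lies in an infinite $p$-cluster $K$, which does not contain $x$. The subtree of the FMSF that spans $K$ is therefore contained in $D$. A spanning tree of a locally finite graph has at least as many ends as the graph, so by (iii) $D$ has uncountably many ends. □

PROOF OF THEOREM 1.1. If $G$ is nonunimodular, then $p_c<p_{2\to2}$ by [14, 15], and Propositions 2.2 and 2.3 apply. If $G$ is unimodular, the statement is Theorem 3.12 of [19] together with Theorem 1.2 and Lemma 2.2 of [23]. □

**3. Indistinguishability of WMSF-trees.** In this section we prove Theorem 1.2, leaving one estimate for case (b) to Section 4.

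Both (a) and (b) imply the triangle condition $T_{p_c}^3(o,o)<\infty$. On a unimodular transitive graph this condition gives [1, 4, 16]
$$c\varepsilon\le\theta(p_c+\varepsilon)\le C\varepsilon,\qquad \sum_x\tau_{p_c-\varepsilon}(o,x)\le C/\varepsilon \tag{3.1}$$
for $0<\varepsilon\le\varepsilon_0$. Here we fix $\varepsilon_0<\frac12\min\{p_c,1-p_c\}$. In particular $\theta(p_c)=0$, so the wired trees have one end by Theorem 3.12 of [19].

The plan is as follows. Before the invasion from $o$ reaches $G^*_{p_c+\varepsilon}$, it collects at least of order $\varepsilon^{-2}$ vertices. At a slightly lower level $s$, one of the two types accounts for at least half of the density of $G_s^*$. We show that the invaded set is adjacent to $G_s^*$ at that type along at least of order $\varepsilon^{-1}$ edges, on average. Moving the label of any one of these edges into a window of width of order $\varepsilon$ gives $o$ that type. So this type has probability bounded below, whatever the first steps of the invasion were, and a zero–one law follows.

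The relabeling is a quantitative relative of the weak insertion tolerance of [23, 24], which goes back to [20]. The preliminary reduction to the invasion is in the spirit of the reductions to tail properties in [17] and to the ancestral line in [2].

Fix a type function $f$. Let $U^*$ be an independent copy of $U$. For a finite set $F\subset E$, let $U^F$ equal $U^*$ on $F$ and $U$ elsewhere.

LEMMA 3.1. *Almost surely, for every finite $F$ and every vertex $y$ that has the same future in $U$ and $U^F$, we have $f(U,y)=f(U^F,y)$.*

PROOF. Fix $F$ and write $U'=U^F$. The two wired forests differ in finitely many edges ([19], Lemma 3.15). Let $Y$ be the set of vertices whose future, in $U$ or in $U'$, contains an endpoint of one of these edges or of an edge of $F$. Since pasts are finite, $Y$ is finite. A vertex outside $Y$ has the same future, with the same labels, in both configurations.

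For $p>p_c$, let $\pi_p(x)$ be the first vertex of $\gamma(x)$ beyond which $\gamma(x)$ is $p$-open, and let $W_p(x)=\{z:\pi_p(z)=\pi_p(x)\}$. These sets form an equivariant partition of $V$ into finite sets, each contained in one tree.

If $x$ and $z$ are in the same tree, their common future has a label greater than $p_c$, because $\theta(p_c)=0$. Once $p$ is below that label, $z\in W_p(x)$. Hence $|W_p(x)|\to\infty$ as $p\downarrow p_c$. For $x\notin Y$, the set $W_p(x)\setminus Y$ is the same in $U$ and $U'$.

Let $h(U,z)$ be the conditional expectation of $f(U,z)$ given the labels within distance $R$ of $z$. Then $\rho:=\mathbf E|h(U,o)-f(U,o)|$ tends to $0$ as $R\to\infty$. Let $\bar h_p(U,x)$ be the average of $h(U,\cdot)$ over $W_p(x)$. Let each $z$ distribute mass $|h(U,z)-f(U,z)|$ evenly over $W_p(z)$. The mass transport principle gives
$$\mathbf E|\bar h_p(U,x)-f(U,x)|\le\rho,$$
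and the same holds for $U'$.

We have $h(U,z)=h(U',z)$ for all but finitely many $z$. So on $\{x\notin Y\}$, the difference $\bar h_p(U,x)-\bar h_p(U',x)$ tends to $0$ as $p\downarrow p_c$. Fatou's lemma yields
$$\mathbf P[x\notin Y,\ f(U,x)\ne f(U',x)]\le2\rho .$$
Letting $R\to\infty$, we see that no vertex outside $Y$ changes type. Apply this to a vertex of $\gamma(y)\setminus Y$. □

From now on the invasion starts at $o$. Let $\mathcal F_n$ be generated by the first $n$ invaded vertices and the labels of the edges incident to them, and let $\mathcal F_\infty=\sigma(\bigcup_n\mathcal F_n)$.

LEMMA 3.2. *The type of $o$ is $\mathcal F_\infty$-measurable, up to a null set.*

PROOF. Given $\mathcal F_\infty$, the labels of the edges incident to no invaded vertex are independent and uniform. Resampling finitely many of them changes neither the invasion nor the future of $o$. By Lemma 3.1 it does not change the type of $o$. Now apply Kolmogorov's zero–one law conditionally on $\mathcal F_\infty$. □

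For $p>p_c$, let $K_1,\dots,K_{N_p}$ be the finite $p$-clusters filled by the invasion, in order, and let $S_p$ be their union. If $o\in G_p^*$, then $N_p=0$ and $S_p=\varnothing$. Call the sets $K_1\cup\dots\cup K_j$, $1\le j\le N_p$, the *stages*. Whether a given finite set $A$ is a stage, and if so which stages precede it, is determined by the labels of the edges incident to $A$.

For $p_c<s<p$, a *contact* is an edge $(u,y)$ with $u\in S_p$ and $y\in G_s^*$. Its type is the type of $y$. Let $X$ be the number of contacts, and $X_1$ the number of contacts of type $1$.

LEMMA 3.3. *We have $(p-s)\mathbf E[X]\le1$. Moreover, for every $B\in\mathcal F_n$,*
$$\mathbf P[B,\ f(U,o)=1]\ge(p-s)\big(\mathbf E[X_1\mathbf 1_B]-\Delta n\big).$$

PROOF. Suppose that $e=(u,y)$ is a contact for $U$ and that $U^*(e)\in(s,p)$. The latter event is independent of $U$ and has probability $p-s$. Put $U'=U^{\{e\}}$. Since $S_p$ is a union of $p$-clusters, every edge of $\partial S_p$ has $U$-label at least $p$. In particular, the labeled graph $G_s$ is the same in $U$ and $U'$.

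The invasion in $U'$ agrees with that in $U$ until it takes $e$. It takes $e$ at the latest when it has filled $S_p$. Since $S_p$ is disjoint from $G_s^*$, the edge $e$ is the one through which the invasion in $U'$ first reaches $G_s^*$. Thus
$$(p-s)\,\mathbf P[e\text{ is a contact}]\le\mathbf P[\text{the invasion first reaches }G_s^*\text{ through }e].$$
The events on the right are disjoint, so summing over $e$ proves the first claim.

The future of $y$ is $s$-open, and whether an $s$-open edge is in the WMSF depends only on the labeled graph $G_s$. So $y$ has the same future in $U$ and $U'$. By Lemma 3.1,
$$f(U',o)=f(U',y)=f(U,y).$$
Also, $U\in B$ implies $U'\in B$, unless $e$ is one of the at most $\Delta n$ edges incident to the first $n$ invaded vertices. The same summation, restricted to the other contacts of type $1$ and to the event $B$, proves the second claim. □

LEMMA 3.4. *For $p>p_c$ and $\eta\in(0,1)$,*
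$$\mathbf P\Big[|S_p|\le\frac{\eta^3}{\Delta\,\theta(p)^2}\Big]\le2\eta+\theta(p).$$

PROOF. Write $\theta=\theta(p)$. Explore the $p$-clusters in the order in which the invasion enters them. Within a cluster, proceed breadth first, testing one edge at a time for being $p$-open. Test only edges that lead to undiscovered vertices. When a cluster is complete, reveal all labels incident to it; they determine where the next cluster starts.

Let $M$ be the conditional probability that the current cluster is infinite. At the start of a cluster $M\le\theta$, and during its exploration $M$ is a martingale. A tested edge can be pivotal only if its new endpoint is joined to infinity through undiscovered vertices. Hence each test changes $M$ by at most $\theta$.

Some explored cluster is infinite, and during its exploration $M\to1$ by Lévy's zero–one law. So there is a first time at which $M\ge\eta$, and at that time $M\le\eta+\theta$. The cluster then being explored is infinite with probability at most $\eta+\theta$.

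For this cluster to be completed within $k$ further tests, $M$ must fall to $0$. By Chebyshev's inequality, this has probability at most $k\theta^2/\eta^2$. If the cluster is finite and needs more than $k$ further tests, then $\Delta|S_p|\ge k+1$. Take $k=\lfloor\eta^3/\theta^2\rfloor$. □

Call a finite set $A$ *$(s,r)$-sparse* if
$$\sum_{x,u\in A:\ \operatorname{dist}(x,u)>r}\tau_s(x,u)\le|A|/4 .$$

LEMMA 3.5. *For each $\eta>0$ there are $r\ge1$, $\delta>0$ and $\kappa\in(0,1/2]$ such that the following holds for all small $\varepsilon$. With $p=p_c+\varepsilon$ and $s=p_c+\kappa\varepsilon$,*
$$\mathbf P\big[\,|S_p|\ge\delta\varepsilon^{-2}\text{ and }S_p\text{ is $(s,r)$-sparse}\,\big]\ge1-\eta .$$

PROOF IN CASE (a). The size bound follows from Lemma 3.4 and (3.1). For sparsity, take $\kappa=1/2$, fix $p_c<p_0<p_1<p_{2\to2}$, and write $p_0=p_1^\beta$ with $\beta>1$.

An increasing event satisfies $\mathbf P_{p^\beta}[\,\cdot\,]\le\mathbf P_p[\,\cdot\,]^\beta$ ([8], Theorem 2.38), so $\tau_s\le\tau_{p_1}^\beta$ for $s\le p_0$. Since $\tau_{p_1}(o,\cdot)\in\ell^2(V)$, its supremum $t_r$ outside the ball of radius $r$ tends to $0$. The sum in the definition of sparsity is at most $t_r^{\beta-1}\|T_{p_1}\|\,|A|$. So for large $r$, every finite set is $(s,r)$-sparse for all $s\le p_0$. □

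PROOF OF THEOREM 1.2. Fix $\eta>0$, and let $r,\delta,\kappa,p,s$ be as in Lemma 3.5. Replacing $f$ by $1-f$ if necessary, we may assume that along some sequence $\varepsilon\downarrow0$,
$$\mathbf P[o\in G_s^*,\ f(U,o)=1]\ge\theta(s)/2. \tag{3.2}$$
We shall show that $\mathbf P[f(U,o)=0]\le\eta$.

Fix $B\in\mathcal F_n$, and take $\varepsilon$ in the sequence so small that $n\le\delta\varepsilon^{-2}$. Call a finite set *good* if it is $(s,r)$-sparse and has at least $\delta\varepsilon^{-2}$ vertices. Let $\mathcal G_A$ be the event that $A$ is the first good stage. These events are disjoint, and their union has probability at least $1-\eta$.

Fix a good set $A$, let $F$ be the set of edges incident to $A$, and put $\widetilde U=U^F$. The event $B\cap\mathcal G_A$ is determined by the $U$-labels on $F$, so it is independent of $\widetilde U$.

Say that $x\in A$ *escapes* if, in the configuration $\widetilde U$, it lies in $G_s^*$, it has type $1$, and its future contains no vertex of $A$ at distance more than $r$ from $x$. If $x\in G_s^*$ and $u\in\gamma(x)$, then there are edge-disjoint $s$-open paths from $x$ to $u$ and from $u$ to infinity. By the BK inequality, this has probability at most $\tau_s(x,u)\theta(s)$. By (3.2) and sparsity, the expected number of escaping vertices is therefore at least
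$$\theta(s)|A|/2-\theta(s)|A|/4=\theta(s)|A|/4 .$$

For an escaping $x$, let $(u,y)$ be the edge by which its $\widetilde U$-future leaves $A$ for the last time. Since $\operatorname{dist}(x,u)\le r$, each edge arises from at most $b_r$ vertices $x$, where $b_r$ is the size of a ball of radius $r$.

We claim that on $\mathcal G_A$ the edge $(u,y)$ is a contact of type $1$ *for $U$*. The $\widetilde U$-future of $y$ is $s$-open and avoids $A$. It is therefore $s$-open in $U$ too, and $(u,y)$ is a contact. The $s$-cluster of $y$ in $U$ is infinite, hence disjoint from $A\subset S_p$. So all its edges have the same labels in $U$ and $\widetilde U$.

If an edge of our ray were largest on a cycle or bi-infinite path in $U$, that cycle or path would lie in this cluster, and the edge would be largest on it in $\widetilde U$ too. This is impossible, so the ray lies in the WMSF of $U$. Thus $y$ has the same future in both configurations. Lemma 3.1 gives $f(U,y)=f(\widetilde U,y)=1$, as claimed.

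Summing over the good sets $A$, we obtain
$$\mathbf E[X_1\mathbf 1_B]\ge\frac{\theta(s)\,\delta\varepsilon^{-2}}{4b_r}\,(\mathbf P[B]-\eta).$$
Now $\theta(s)\ge c\kappa\varepsilon$ and $\varepsilon/2\le p-s\le\varepsilon$. Apply Lemma 3.3 and let $\varepsilon\downarrow0$ along the sequence. This gives
$$\mathbf P[B,\ f(U,o)=1]\ge c'\,(\mathbf P[B]-\eta),$$
where $c'>0$ depends on $\eta$, but not on $n$ or $B$.

By approximation, the inequality holds for every $B\in\mathcal F_\infty$. By Lemma 3.2 we may take $B=\{f(U,o)=0\}$, and we get $\mathbf P[f(U,o)=0]\le\eta$.

So for every $\eta>0$, one of the two types has probability at most $\eta$. Hence the type of $o$ is almost surely constant, and by transitivity all vertices have that type. Finally, an invariant property of the wired tree of $x$, or of the free tree of $x$, defines a type function. □

**4. Sparsity in high dimensions.** It remains to prove Lemma 3.5 in case (b). Not every finite subset of $\mathbb Z^d$ is sparse, so we need information about $S_p$. We show that it is covered by $O(1/\varepsilon)$ slightly subcritical clusters, and we estimate the energy of their union.

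Bai, Gu and Peres ([3], Sections 4–7) also bound the size of the set invaded before $G_p^*$ is reached, using capacity, contact edges and dyadic windows of labels. Lemmas 4.2 and 4.4 are close to their estimates. We give direct proofs of the forms that we need.

For $r\ge1$ put $g_r(x)=(r^2+|x|^2)^{-(d-2)/2}$, and let $g=g_1$. Each $g_r$ is a mixture of Gaussians, so
$$\|\varphi\|_r^2=\sum_{x,y}\varphi(x)\varphi(y)g_r(x-y)$$
is a positive semidefinite quadratic form on $\ell^1(\mathbb Z^d)$. Write $\mathcal E_r(A)=\|\mathbf 1_A\|_r^2$ and $\mathcal E=\mathcal E_1$. For finite $S$, define
$$\operatorname{cap}(S)=\max_{\varnothing\ne A\subseteq S}|A|^2/\mathcal E(A),\qquad \operatorname{cap}(\varnothing)=0.$$

We use the intrinsic one-arm bound of Kozma and Nachmias [18]. It says that in any subgraph of $G$, the $p_c$-cluster of a given vertex contains a vertex at intrinsic distance $\ell$ with probability at most $C/\ell$. The following is a standard consequence.

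LEMMA 4.1. *For $0<\varepsilon\le\varepsilon_0$, we have $\tau_{p_c+\varepsilon}(x,y)\le Cg(x-y)+C\varepsilon^2$.*

PROOF. Let $p=p_c+\varepsilon$ and $\ell=\lceil1/\varepsilon\rceil$. Given the unlabeled graph $G_p$, any chosen $p$-open path of length at most $2\ell$ is $p_c$-open with probability at least $(p_c/p)^{2\ell}\ge c$. So $x$ and $y$ are joined by such a path with probability at most $Cg(x-y)$.

A geodesic of $G_p$ that is $p_c$-open is also a geodesic of $G_{p_c}$. The same comparison thus shows that the one-arm bound for radius $\ell$ holds at level $p$, in any subgraph.

If $x$ and $y$ are connected at intrinsic distance greater than $2\ell$, their intrinsic balls of radius $\ell$ are disjoint and both reach radius $\ell$. Reveal the ball around $x$. Then delete the vertices at intrinsic distance less than $\ell$ from $x$, and apply the one-arm bound to $y$ in the remaining graph. The probability is at most $(C/\ell)^2$. □

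LEMMA 4.2. *For $0<\varepsilon\le\varepsilon_0$ and $M\ge1$, we have $\mathbf P[\operatorname{cap}(S_{p_c+\varepsilon})\ge M^2\varepsilon^{-2}]\le C/M$.*

PROOF. We may assume $M\ge2$. Put $p=p_c+\varepsilon$ and $s=p_c+\varepsilon/M$. Let $S$ be a deterministic finite set with $\operatorname{cap}(S)\ge M^2\varepsilon^{-2}$, and let $A\subseteq S$ attain the maximum. The set
$$A'=\Big\{a\in A:\sum_{x\in A}g(a-x)\le2\mathcal E(A)/|A|\Big\}$$
contains at least half of $A$.

Given any $u\in\mathbb Z^d$, let $a$ be a nearest point of $A'$. Then $|a-x|\le2|u-x|$ for all $x\in A'$, so $\sum_{x\in A'}g(u-x)\le C\mathcal E(A)/|A|$. By Lemma 4.1,
$$\frac1{|A'|}\sum_{x\in A'}\tau_s(x,u)\le C\varepsilon^2/M^2\qquad\text{for every }u .$$

Let $\theta_S(y)$ be the probability that $y$ lies in an infinite $s$-cluster of $G\setminus S$. Split an open ray from $x\in S$ at its last exit from $S$. The BK inequality gives
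$$\theta(s)\le\sum_{(u,y)\in\partial S}\tau_s(x,u)\,\theta_S(y).$$
Averaging over $x\in A'$ and using (3.1), we get $\sum_{(u,y)\in\partial S}\theta_S(y)\ge cM/\varepsilon$.

Condition on $S$ being the first stage of capacity at least $M^2\varepsilon^{-2}$. The labels in $G\setminus S$ remain independent and uniform, so the conditional expectation of $X$ is at least $cM/\varepsilon$. Since $\mathbf E[X]\le2/\varepsilon$ by Lemma 3.3, such a stage exists with probability at most $C/M$. □

Put $\alpha=1-6/d>0$ and $a_r=(g*g*g_r)(0)$. Since $d>6$, we have $a_1<\infty$, and $a_r\to0$ by dominated convergence.

LEMMA 4.3. *Let $0<\varepsilon\le\varepsilon_0$, and let $H$ be the union of the first $J$ clusters of $G_{p_c-\varepsilon}$ filled by the invasion. Then*
$$\mathbf E[\mathcal E_r(H)]\le C\big(a_rJ/\varepsilon+J^{2-\alpha}\big).$$

PROOF. Write $q=p_c-\varepsilon$. Let the clusters be $Q_1,\dots,Q_J$, entered at the distinct vertices $v_1,\dots,v_J$. Condition on $Q_1,\dots,Q_{j-1}$ and the labels incident to them. Then $v_j$ is determined, and $Q_j$ is distributed as the $q$-cluster of $v_j$ in a subgraph of $G$. Let $m_j$ be the conditional expectation of the function $\mathbf 1_{Q_j}$, so that $0\le m_j(x)\le Cg(x-v_j)$.

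Since $(g*g*g)(x)\le C(1+|x|)^{6-d}$, its sum over any $J$ distinct points is at most $CJ^{6/d}$. Hence
$$\Big\|\sum_jm_j\Big\|_r^2\le C\sum_{i,j}(g*g*g)(v_i-v_j)\le CJ^{2-\alpha}.$$

The tree-graph inequality and (3.1) give
$$\mathbf E\|\mathbf 1_{Q_j}\|_r^2\le\sum_{w,x,y}\tau_q(o,w)\tau_q(w,x)\tau_q(w,y)\,g_r(x-y)\le Ca_r/\varepsilon .$$
The functions $\mathbf 1_{Q_j}-m_j$ are martingale differences, so they are orthogonal in expectation for our quadratic form. Therefore
$$\mathbf E\Big\|\sum_j(\mathbf 1_{Q_j}-m_j)\Big\|_r^2\le Ca_rJ/\varepsilon .$$
Combine the two bounds using $\|\varphi+\psi\|_r^2\le2\|\varphi\|_r^2+2\|\psi\|_r^2$. □

Put $L=32\Delta$. For $\lambda\ge1$, define the event
$$\mathcal D(\varepsilon,\lambda)=\{N_{p_c+\varepsilon}>L\lambda/\varepsilon\}\cup\{|S_{p_c+\varepsilon}|>\lambda\varepsilon^{-2}\}.$$
Note that $N_p$ is also the number of invaded edges with label at least $p$.

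LEMMA 4.4. *As $\lambda\to\infty$, we have $\mathbf P[\mathcal D(\varepsilon,\lambda)]\to0$ uniformly in $0<\varepsilon\le2\varepsilon_0$.*

PROOF. Let $\varepsilon\le\varepsilon_0$ and $p=p_c+\varepsilon$. Put $n=\lfloor\lambda\varepsilon^{-2}\rfloor$ and $J=\lfloor L\lambda/\varepsilon\rfloor+1$, and let $H$ be as in Lemma 4.3.

Reveal each label when its edge first becomes incident to the invaded set. The revealed labels form an independent uniform sequence. Let $Z$ count those among the first $\Delta n$ that lie within $2\varepsilon$ of $p_c$. This is a binomial variable of mean at most $4\Delta\lambda/\varepsilon$, so Chebyshev's inequality gives
$$\mathbf P[Z>L\lambda/(4\varepsilon)]\le\varepsilon/\lambda. \tag{4.1}$$

Suppose that $Z\le L\lambda/(4\varepsilon)$ and that $\mathcal D(2\varepsilon,3\lambda/2)$ fails. Among the first $n$ invaded edges, the number with label at least $p_c-\varepsilon$ is then at most
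$$N_{p_c+2\varepsilon}+Z\le L\lambda/\varepsilon .$$
It follows that
$$\text{the first $n$ invaded vertices lie in }H. \tag{4.2}$$

If $|S_p|\le n$, then every invaded edge with label at least $p$ is among the first $n$ invaded edges. So $N_p\le L\lambda/\varepsilon$, and $\mathcal D(\varepsilon,\lambda)$ fails.

If $|S_p|>n$, then (4.2) gives $\operatorname{cap}(S_p)\ge n^2/\mathcal E(H)$. By Lemma 4.3,
$$\mathbf E[\mathcal E(H)]/n^2\le C\varepsilon^2\big(\lambda^{-1}+(\varepsilon/\lambda)^\alpha\big)\le C\varepsilon^2\lambda^{-\alpha}.$$
Take $M=\lambda^{\alpha/3}$. By Markov's inequality, $n^2/\mathcal E(H)\ge M^2\varepsilon^{-2}$ outside an event of probability at most $C\lambda^{-\alpha/3}$. Together with Lemma 4.2 and (4.1), this proves
$$\mathbf P[\mathcal D(\varepsilon,\lambda)]\le\mathbf P[\mathcal D(2\varepsilon,3\lambda/2)]+C\lambda^{-\alpha/3}.$$

Iterate until the first argument lies in $(\varepsilon_0,2\varepsilon_0]$. The error terms form a geometric series. The last event implies $|S_{p_c+\varepsilon_0}|>\lambda$, because $N_t\le|S_t|$ and $S_t$ decreases in $t$. Thus, for all $\varepsilon\le2\varepsilon_0$,
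$$\mathbf P[\mathcal D(\varepsilon,\lambda)]\le C\lambda^{-\alpha/3}+\mathbf P[|S_{p_c+\varepsilon_0}|>\lambda].$$
The right side tends to $0$, since $S_{p_c+\varepsilon_0}$ is finite. □

PROOF OF LEMMA 3.5 IN CASE (b). By Lemmas 3.4 and 4.4, and by (3.1), (4.1) and (4.2), we can choose $\delta$ and $\lambda$ so that for all small $\varepsilon$, with probability at least $1-\eta/2$,
$$\delta\varepsilon^{-2}\le|S_p|\le\lambda\varepsilon^{-2}\quad\text{and}\quad S_p\subseteq H .$$
Here $H$ is as in the last proof.

If $\operatorname{dist}(x,u)>r$, then $g(x-u)\le Cg_r(x-u)$. So on this event, Lemma 4.1 gives
$$\sum_{x,u\in S_p:\ \operatorname{dist}(x,u)>r}\tau_s(x,u)\le C\mathcal E_r(H)+C\kappa^2\lambda|S_p| .$$
Choose $\kappa\le 1/2$ so that the second term is at most $|S_p|/8$. For the first term, Lemma 4.3 gives
$$\varepsilon^2\,\mathbf E[\mathcal E_r(H)]\le C(a_r\lambda+\lambda^2\varepsilon^\alpha).$$
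Choose $r$ large, and then $\varepsilon$ small. By Markov's inequality, the first term is at most $\delta\varepsilon^{-2}/8$ with probability at least $1-\eta/2$. On the intersection of the two events, $S_p$ has the required size and is $(s,r)$-sparse. □

REMARK 4.5. We have not proved Conjecture 6.11 of [19] in full. It remains open for general amenable transitive graphs, and in particular for nearest-neighbor $\mathbb Z^d$ with $3\le d\le10$. For $7\le d\le10$, only the two-point estimate in (b) is missing. In low dimensions, Lemmas 3.1–3.4 still hold once $\theta(p_c)=0$ is known. However, the count of contacts uses sparsity and the upper bound on $\theta$ in (3.1), and neither is expected to hold there.
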